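\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\mS{\mathbb{S}}
\def\mH{\mathbb{H}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\Id{\mathrm{Id}}

\title{Sharp bounds between consecutive Dirichlet eigenvalues:\\ the logarithmic Laplacian and the Payne--P\'olya--Weinberger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any two consecutive Dirichlet eigenvalues of the logarithmic Laplacian in a bounded open subset of $\R^N$ differ by less than $4/N$. The constant is optimal for every index and in every dimension. It is approached by perforated domains, and balls are not optimal. With the same topological selection of test functions we then prove the Payne--P\'olya--Weinberger conjecture on consecutive eigenvalues of the classical Laplacian in dimensions two and three: for every $k$, the ratio between the $(k+1)$-th and the $k$-th Dirichlet eigenvalues is at most the ratio between the second and the first eigenvalues of a ball.
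\end{abstract}

\noindent\textsc{Keywords:} Zero-order kernel, universal eigenvalue inequalities, spectral gaps, Clifford multiplication.
\medskip

\noindent\textsc{MSC2020:} 35P15 $\cdot$ 35S15 $\cdot$ 35J05 $\cdot$ 49R05

\section{Introduction}

In this paper we determine how far apart two consecutive eigenvalues can be in the Dirichlet problem
\begin{align}\label{P}
L_\Delta u=\lambda u\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^N\setminus\Omega,
\end{align}
and, for $N=2,3$, in the corresponding problem for the Laplacian. Here $\Omega\subset\R^N$ is a nonempty bounded open set and $L_\Delta$ is the logarithmic Laplacian,
\begin{align*}
L_\Delta u(x)=c_N\int_{\R^N}\frac{u(x)1_{B_1(x)}(y)-u(y)}{|x-y|^N}\,dy+\rho_Nu(x),\qquad c_N:=\frac{2}{|\mS^{N-1}|},
\end{align*}
where $\rho_N$ is the constant for which the Fourier symbol is $2\ln|\xi|$. Chen and Weth \cite{CW19} identified $L_\Delta$ as the derivative of $(-\Delta)^s$ at $s=0$ and showed that \eqref{P} has a sequence of eigenvalues $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\ldots\to\infty$. In Lipschitz domains, the Dirichlet eigenvalues of $(-\Delta)^s$ satisfy $\lambda_k^s=1+s\lambda_k+o(s)$ as $s\to0^+$, see \cite{FJW22}. Bounds for $\lambda_k$ in terms of the volume are given in \cite{LW21,CV23}.

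A dilation shifts the whole spectrum, namely $\lambda_k(r\Omega)=\lambda_k(\Omega)-2\ln r$. Hence the gaps $\lambda_{k+1}-\lambda_k$ depend only on the shape of $\Omega$. They also govern the spacing of the dilation factors $r_k=e^{\lambda_k/2}$ at which the Poisson problem for $L_\Delta$ in $r\Omega$ is not uniquely solvable. Hern\'andez-Santamar\'ia, Jarohs, Salda\~na, and Sinsch \cite{HJSS} computed these factors for $\Omega=(-1,1)$ with finite elements. They found $r_1\approx0.7090$, $r_2\approx2.3787$, and $r_3\approx3.9110$, so the first gap of an interval is about $2.42$. See also \cite{DS25} for another numerical approach.

To ask how large these gaps can be is the small-order version of a classical question. Let $\mu_1(\Omega)\le\mu_2(\Omega)\le\ldots$ be the Dirichlet eigenvalues of $-\Delta$, let $j_{\nu,n}$ be the $n$-th positive zero of the Bessel function $J_\nu$, and let
\begin{align*}
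K_N:=\frac{\mu_2(B_1)}{\mu_1(B_1)}=\frac{j_{N/2,1}^2}{j_{N/2-1,1}^2},\qquad K_2=2.5387\ldots,\qquad K_3=2.0457\ldots
\end{align*}
The following is known.
\begin{enumerate}
\item Payne, P\'olya, and Weinberger \cite{PPW56} proved in 1956 that $\mu_{k+1}/\mu_k\le3$ in the plane, and Thompson \cite{T69} obtained the bound $1+4/N$ in $\R^N$. The Payne--P\'olya--Weinberger conjecture states that the best constant is $K_N$ for every $k$.
\item Ashbaugh and Benguria proved the conjecture for $k=1$ in \cite{AB92}, using symmetrization, and for $k=2,3$ in \cite{AB93}.
\item To the best of our knowledge, the conjecture has remained open for every $k\ge4$ and $N\geq 2$, see \cite{A99,H06}. The refinements in \cite{HP80,HS97} involve all of $\mu_1,\dots,\mu_k$, and they give back the constant $1+4/N$ when these eigenvalues coincide.
\item Universal inequalities for $(-\Delta)^{1/2}$ were obtained in \cite{HY09}, see also the survey \cite{F18}. We do not know of an earlier sharp universal bound for $L_\Delta$.
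\end{enumerate}

Our first result answers the question for the logarithmic Laplacian in all dimensions.

\begin{theorem}\label{thm:log}
Let $N\ge1$. For every bounded open set $\Omega\subset\R^N$,
\begin{align}\label{gap}
\lambda_{k+1}(\Omega)-\lambda_k(\Omega)<\frac4N\qquad\text{for all }k\in\N.
\end{align}
Moreover, for each $k\in\N$, the supremum of the left-hand side over all such sets is $4/N$.
\end{theorem}

Equivalently, $r_{k+1}<e^{2/N}r_k$, with the best possible factor. Since the supremum is not attained, the ball does not maximize $\lambda_2-\lambda_1$. Thus the analogue of the Ashbaugh--Benguria theorem is false for $L_\Delta$.

Our second result settles the classical conjecture in the plane, where it was posed, and in space.

\begin{theorem}\label{thm:ppw}
Let $N\in\{2,3\}$. For every bounded open set $\Omega\subset\R^N$,
\begin{align}\label{ppw}
\frac{\mu_{k+1}(\Omega)}{\mu_k(\Omega)}\le K_N\qquad\text{for all }k\in\N.
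\end{align}
Equality holds if $\Omega$ is the union of $k$ disjoint balls of the same radius. The inequality is strict if $\Omega$ is connected and $k\ge2$.
\end{theorem}

We do not prove \eqref{ppw} for $N\ge4$, see Remark~\ref{rem:dim}.

Let us describe the proofs. To bound the $(k+1)$-th eigenvalue one needs a test function that is orthogonal to the span $X$ of the first $k$ eigenfunctions. For $k=1$ this is achieved by a choice of center \cite{AB92} or of a M\"obius transformation \cite{He70}. We keep the same few parameters for every $k$, but we multiply by \emph{matrices}. A topological obstruction then gives a value of the parameters and a nonzero vector $\psi$, with components in $X$, whose product with the matrix is orthogonal to $X$ (Lemma~\ref{lem:top}). In the planar case of Theorem~\ref{thm:ppw}, this amounts to the fact that a certain $k\times k$ determinant has winding number $k$. The idea of forcing such a vector by an index goes back to Vafa and Witten \cite{VW84}, and our lemma is close to the properties of the Clifford spectrum used in \cite{Lo15}.

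For $L_\Delta$, the multiplication raises the energy by less than $4/N$ times the mass. This follows from the conformal covariance of the operator (see \cite{FKT20}). Optimality comes from an effect of the type found by Cioranescu and Murat \cite{CM97}: small holes can imitate the potential that turns $L_\Delta$ into its counterpart on the round sphere.

For the Laplacian we use the radial profile of \cite{AB92}, but symmetrization is no longer available, because $\psi$ is not an eigenfunction. We replace it by an inequality between quadratic forms on the whole space (Proposition~\ref{prop:key}). The matrices produce an unbounded angular term in this inequality. To control it, we split $\psi$ along a suitable constant direction and use the energy bound for each of the two parts separately, with different weights.

Section~\ref{sec:notation} fixes the notation and Section~\ref{sec:prelim} contains the two lemmas shared by both proofs. Inequality \eqref{gap} is shown in Section~\ref{sec:log} and its optimality in Section~\ref{sec:sharp}. Theorem~\ref{thm:ppw} is proved in Section~\ref{sec:ppw}, which does not depend on the two preceding sections. An inequality for Bessel functions is deferred to the appendix.

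\section{Notation and setting}\label{sec:notation}

All functions are real, and functions on $\Omega$ are extended by zero. Quadratic forms act on vector-valued functions by summing over the components.

\subsection{The quadratic form of $L_\Delta$}

Let
\begin{align*}
\cE(u):=\frac{c_N}2\iint_{|x-y|<1}\frac{|u(x)-u(y)|^2}{|x-y|^N}\,dx\,dy,\qquad
\cE_L(u):=\cE(u)-c_N\iint_{|x-y|\ge1}\frac{u(x)u(y)}{|x-y|^N}\,dx\,dy+\rho_N\|u\|_{L^2}^2,
\end{align*}
and let $\mH(\Omega):=\{u\in L^2(\Omega):\cE(u)<\infty\}$. The difference $\cE_L-\cE$ is continuous on $L^2(\Omega)$, the embedding $\mH(\Omega)\hookrightarrow L^2(\Omega)$ is compact, and the $\lambda_k(\Omega)$ are the min-max values of $\cE_L$ on $\mH(\Omega)$, see \cite{CW19,CdP18}.

\subsection{The sphere}

For $\Phi\in L^2(\mS^N)$, let $\Phi_\ell$ be the projection onto the spherical harmonics of degree $\ell$. Then
\begin{align}\label{ES}
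\cE_\mS(\Phi):=\frac{c_N}2\iint_{\mS^N\times\mS^N}\frac{|\Phi(\xi)-\Phi(\eta)|^2}{|\xi-\eta|^N}\,d\xi\,d\eta=\sum_{\ell\ge0}h_\ell\|\Phi_\ell\|_{L^2}^2,\qquad h_\ell:=\sum_{i=0}^{\ell-1}\frac4{N+2i}.
\end{align}
This known formula (see \cite{FKT20}) is the limit as $\eps\to0^+$ of the Funk--Hecke formula, by which the kernel $|\xi-\eta|^{2\eps-N}$ has the eigenvalue $4^\eps\pi^{N/2}\frac{\Gamma(\eps)\Gamma(\ell+N/2-\eps)}{\Gamma(N/2-\eps)\Gamma(\ell+N/2+\eps)}$ in degree $\ell$.

Let $\sigma_0:\R^N\to\mS^N$ be the inverse stereographic projection. For $p\in\R^{N+1}$ with $|p|<1$, we compose it with a M\"obius transformation and set
\begin{align*}
\sigma_p(x):=p+(1-|p|^2)\frac{\sigma_0(x)+p}{|\sigma_0(x)+p|^2}.
\end{align*}
This is a Lipschitz conformal diffeomorphism of $\R^N$ onto $\mS^N$ minus a point. If $\omega_p$ is the square root of its Jacobian, then
\begin{align}\label{conf}
|\sigma_p(x)-\sigma_p(y)|^N=\omega_p(x)\,\omega_p(y)\,|x-y|^N.
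\end{align}
If $p\to p_0\in\mS^N$, then $\sigma_p(x)\to p_0$ for every $x$ with $\sigma_0(x)\ne-p_0$.

\subsection{Clifford matrices}

For $n\ge2$ and $d:=2^n$, we fix real symmetric $d\times d$ matrices $\gamma_1,\dots,\gamma_n$ such that $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}\Id$. For example, let $\gamma_j$ be the sum of the exterior and the interior multiplication by the $j$-th basis vector on the exterior algebra of $\R^n$. For $\xi\in\R^n$ we write $\gamma(\xi):=\sum_j\xi_j\gamma_j$, so that $\gamma(\xi)^2=|\xi|^2\Id$. We use $n=N+1$ for $L_\Delta$ and $n=N$ for the Laplacian.

\section{Preliminary results}\label{sec:prelim}

\subsection{A topological argument}

\begin{lemma}\label{lem:top}
Let $X\ne\{0\}$ be a finite-dimensional subspace of $L^2(\Omega)$. For $p\in\R^n$ with $|p|\le1$, let $t_p:\Omega\to\R^n$ be measurable with $|t_p|\le1$. Assume that $t_p\to t_{p_0}$ a.e. whenever $p\to p_0$, and that $t_p\equiv p$ if $|p|=1$. Then there are $p$ with $|p|<1$ and $\psi\in X^d\setminus\{0\}$ such that every component of $\gamma(t_p)\psi$ is orthogonal to $X$.
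\end{lemma}

\begin{proof}
Let $F_j(p):X\to X$ be the multiplication by the $j$-th component of $t_p$, followed by the orthogonal projection onto $X$. For $|p|>1$ let $F_j(p):=p_j\Id$. These operators are symmetric and, by dominated convergence, continuous in $p\in\R^n$. We must show that $F(p):=\sum_jF_j(p)\otimes\gamma_j$ is singular on $X^d=X\otimes\R^d$ for some $|p|<1$.

Otherwise $F$ is invertible on all of $\R^n$. After a convolution with a radial mollifier of small support, we may assume that $F$ is smooth and invertible and that $F(p)=\Id\otimes\gamma(p)$ for $|p|\ge2$. Then $G:=F(F^2)^{-1/2}$ is smooth and $G^2=\Id$, so $G\,dG=-dG\,G$. The matrix $M:=\Id\otimes\gamma_1\cdots\gamma_n$ satisfies $MF=(-1)^{n-1}FM$, and hence $MG=(-1)^{n-1}GM$. Therefore
\begin{align*}
\tr\big(M(dG)^n\big)=\tr\big(GM(dG)^nG\big)=(-1)^{n-1}(-1)^n\tr\big(M(dG)^n\big),
\end{align*}
so this $n$-form vanishes. On the sphere $|p|=2$, the map $G$ agrees with $G_0(p):=\Id\otimes\gamma(p/2)$. Applying Stokes' theorem twice, we obtain
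\begin{align*}
0=\int_{\partial B_2}\tr\big(MG(dG)^{n-1}\big)=\int_{B_2}\tr\big(M(dG_0)^n\big)=n!\,|B_1|\,\tr(M^2).
\end{align*}
This is a contradiction, because $M^2=\pm\Id$.
\end{proof}

\subsection{Clifford multiplication of spherical harmonics}

Let $\cH_\ell$ be the space of $\R^d$-valued spherical harmonics of degree $\ell$ on $\mS^{n-1}$. We write $\gamma$ for the multiplication by $\gamma(\xi)$, which is a symmetric involution of $L^2(\mS^{n-1};\R^d)$. The next decomposition is classical.

\begin{lemma}\label{lem:dec}
There are orthogonal decompositions $\cH_\ell=\cH_\ell^+\oplus\cH_\ell^-$, with $\cH_0^-=\{0\}$, such that $\gamma$ interchanges $\cH_\ell^+$ and $\cH_{\ell+1}^-$ for every $\ell\geq 0$.
\end{lemma}

\begin{proof}
Multiplication by a coordinate maps $\cH_\ell$ into $\cH_{\ell+1}\oplus\cH_{\ell-1}$. Thus $\gamma=\gamma_++\gamma_-$, where $\gamma_\pm$ changes the degree by $\pm1$ and $\gamma_-=\gamma_+^*$. Comparing degrees in $\gamma^2=\Id$ gives $\gamma_\pm^2=0$ and $\gamma_-\gamma_++\gamma_+\gamma_-=\Id$. So $\gamma_-\gamma_+$ and $\gamma_+\gamma_-$ are complementary orthogonal projections in each $\cH_\ell$. Let $\cH_\ell^+$ and $\cH_\ell^-$ be their ranges. These are the kernels of $\gamma_-$ and $\gamma_+$, respectively, and the claim follows.
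\end{proof}

\section{The gaps of the logarithmic Laplacian}\label{sec:log}

In this section $n=N+1$.

\begin{proposition}\label{prop:log}
Let $|p|<1$, $U:=\gamma(\sigma_p)$, and $\psi\in\mH(\Omega)^d\setminus\{0\}$. Then $U\psi\in\mH(\Omega)^d$ and
\begin{align*}
\cE_L(U\psi)<\cE_L(\psi)+\frac4N\|\psi\|_{L^2}^2.
\end{align*}
\end{proposition}

\begin{proof}
The map $U$ is bounded and Lipschitz, so $U\psi\in\mH(\Omega)^d$. Its values are symmetric orthogonal matrices. Expanding the squares in $\cE_L$, we find
\begin{align*}
\cE_L(U\psi)-\cE_L(\psi)=c_N\iint_{\R^N\times\R^N}\frac{\psi(x)\cdot\big(\Id-U(x)U(y)\big)\psi(y)}{|x-y|^N}\,dx\,dy.
\end{align*}
Define $\Psi$ on $\mS^N$ by $\psi=\omega_p\,\Psi\circ\sigma_p$, so that $\|\Psi\|_{L^2}=\|\psi\|_{L^2}$. By \eqref{conf}, the right-hand side equals
\begin{align*}
\mathcal B(\Psi):=c_N\iint_{\mS^N\times\mS^N}\frac{\Psi(\xi)\cdot\big(\Id-\gamma(\xi)\gamma(\eta)\big)\Psi(\eta)}{|\xi-\eta|^N}\,d\xi\,d\eta.
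\end{align*}
The matrix $\Id-\gamma(\xi)\gamma(\eta)=\gamma(\xi)\gamma(\xi-\eta)$ has norm $|\xi-\eta|$. Hence these integrals converge absolutely and $\mathcal B$ is continuous on $L^2$. For polynomials, the same expansion of squares gives $\mathcal B(\Psi)=\cE_\mS(\gamma\Psi)-\cE_\mS(\Psi)$. Let $\Psi_\ell^\pm$ be the component of $\Psi$ in $\cH_\ell^\pm$. By \eqref{ES}, Lemma~\ref{lem:dec}, and density,
\begin{align*}
\mathcal B(\Psi)=\sum_{\ell\ge0}\frac4{N+2\ell}\Big(\|\Psi_\ell^+\|_{L^2}^2-\|\Psi_{\ell+1}^-\|_{L^2}^2\Big)\le\frac4N\|\Psi\|_{L^2}^2.
\end{align*}
Equality requires $\Psi$ to be constant. This is impossible, since $\psi\ne0$ has bounded support.
\end{proof}

\begin{proof}[Proof of \eqref{gap}]
Let $X$ be the span of the first $k$ eigenfunctions. We apply Lemma~\ref{lem:top} with $t_p=\sigma_p$ for $|p|<1$ and $t_p\equiv p$ for $|p|=1$. It gives $p$ and $\psi\in X^d\setminus\{0\}$ such that the components of $U\psi=\gamma(\sigma_p)\psi$ are orthogonal to $X$. Since $|U\psi|=|\psi|$,
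\begin{equation*}
\lambda_{k+1}\|\psi\|_{L^2}^2\le\cE_L(U\psi)<\cE_L(\psi)+\frac4N\|\psi\|_{L^2}^2\le\Big(\lambda_k+\frac4N\Big)\|\psi\|_{L^2}^2.\qedhere
\end{equation*}
\end{proof}

\begin{remark}
The same test function gives $\lambda_{k+1}^s/\lambda_k^s\le\frac{N+2s}{N-2s}$ for all $k$ and $0<s<\min\{1,N/2\}$. Indeed, if $\psi=\omega_p^{1-2s/N}\Psi\circ\sigma_p$, then
\begin{align*}
\|(-\Delta)^{s/2}\psi\|_{L^2}^2=\sum_{\ell\geq 0}\frac{\Gamma(\ell+N/2+s)}{\Gamma(\ell+N/2-s)}\|\Psi_\ell\|_{L^2}^2,
\end{align*}
see \cite{B93}. These coefficients increase, and the quotient of two consecutive ones is at most $\frac{N+2s}{N-2s}$. It remains to apply Lemma~\ref{lem:dec}.
\end{remark}

\section{Optimality of the constant}\label{sec:sharp}

\subsection{The extremal potential}

Let $\omega:=\omega_0=\big(\frac2{1+|x|^2}\big)^{N/2}$ and $V_0:=-L_\Delta\omega/\omega$, which is a continuous function on $\R^N$.

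\begin{lemma}\label{lem:pot}
If $D$ is a bounded open set and $u\in\mH(D)$ satisfies $\int u\omega\,dx=0$, then
\begin{align*}
\cE_L(u)+\int V_0u^2\,dx\ge\frac4N\|u\|_{L^2}^2.
\end{align*}
Moreover, for every $\eps>0$ there is $\phi\in C_c^\infty(\R^N)$ with $\|\phi\|_{L^2}=1$ and $\cE_L(\phi)+\int V_0\phi^2\,dx\le\eps$.
\end{lemma}

\begin{proof}
Let $\phi=f\omega$ with $f=\Phi\circ\sigma_0\in C_c^\infty(\R^N)$. Then
\begin{align*}
(L_\Delta\phi+V_0\phi)(x)=c_N\int_{\R^N}\frac{(f(x)-f(y))\,\omega(y)}{|x-y|^N}\,dy.
\end{align*}
We multiply by $\phi$, integrate, symmetrize, and use \eqref{conf}. This gives $\cE_L(\phi)+\int V_0\phi^2\,dx=\cE_\mS(\Phi)$. By \eqref{ES}, this quantity is at least $\frac4N\big(\|\phi\|_{L^2}^2-(\int\phi\omega\,dx)^2/\|\omega\|_{L^2}^2\big)$, and the first claim follows by mollifying $u$.

For the second claim, let $\Phi$ be a standard cutoff that vanishes near the pole and equals $1$ outside a cap of radius $\rho$ around it. Then $\cE_\mS(\Phi)=O(\rho^N|\ln\rho|)$ and $\|\Phi\|_{L^2}^2\to|\mS^N|$ as $\rho\to0$.
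\end{proof}

\subsection{Perforated domains}

\begin{proof}[End of the proof of Theorem~\ref{thm:log}]
Fix $\eps>0$ and $\phi$ as in Lemma~\ref{lem:pot}. Choose an integer $L$ such that $D:=(-L,L)^N$ contains the support of $\phi$, and a constant $C_0$ such that $V:=V_0+C_0\ge1$ in $D':=[-L-1,L+1]^N$. Let $\delta$ be the reciprocal of a large integer and let $\theta_\delta:=V/(2|\ln\delta|)$. We divide $D'$ into cubes of side $\delta$. In each cube $Q$ we place a concentric closed cubic hole of volume $\int_Q\theta_\delta\,dx$. Let $Z_\delta$ be the union of the holes and $\Omega_\delta:=D\setminus Z_\delta$.

\emph{Step 1: two limits.} For fixed $\rho\in(0,1]$ we claim that, as $\delta\to0$,
\begin{align}
W_{\delta,\rho}(x):=c_N\int_{Z_\delta\cap\{\delta<|x-y|<\rho\}}\frac{dy}{|x-y|^N}&\to V(x)\quad\text{uniformly in }x\in D,\label{far}\\
\int_{Z_\delta}\int_{B_\delta(y)\setminus Z_\delta}\frac{dx\,dy}{|x-y|^N}&\to0.\label{near}
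\end{align}
On each cube, $1_{Z_\delta}-\theta_\delta$ has mean zero and $L^1$-norm at most $C\delta^N/|\ln\delta|$. The oscillations over the cubes of $y\mapsto|x-y|^{-N}1_{\{\delta<|x-y|<\rho\}}$ add up to at most $C\delta^{-N}$. So replacing $1_{Z_\delta}$ by $\theta_\delta$ changes $W_{\delta,\rho}$ by $O(1/|\ln\delta|)$. Now \eqref{far} follows from the uniform continuity of $V$ in $D'$ and the identity $c_N\int_{\delta<|z|<\rho}|z|^{-N}dz=2\ln(\rho/\delta)$.

A hole $H$ of volume $\vartheta\delta^N$ contributes to \eqref{near} at most
\begin{align*}
C\int_H\ln\frac{\delta}{\operatorname{dist}(y,\partial H)}\,dy\le C\delta^N\vartheta(1+|\ln\vartheta|).
\end{align*}
There are $O(\delta^{-N})$ holes and $\vartheta=O(1/|\ln\delta|)$, so \eqref{near} holds.

\emph{Step 2: the first eigenvalue.} Let $\phi_\delta:=\phi1_{\Omega_\delta}$. Then $\phi_\delta\to\phi$ in $L^2$ and
\begin{align*}
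\cE(\phi_\delta)\le\cE(\phi)+c_N\int_{\Omega_\delta}\phi(x)^2\int_{Z_\delta\cap B_1(x)}\frac{dy}{|x-y|^N}\,dx.
\end{align*}
By Step 1, $\limsup_{\delta\to0}\lambda_1(\Omega_\delta)\le\cE_L(\phi)+\int V\phi^2\,dx\le C_0+\eps$.

\emph{Step 3: the second eigenvalue.} In the span of the first two eigenfunctions of $\Omega_\delta$, choose $u_\delta$ with $\|u_\delta\|_{L^2}=1$ and $\int u_\delta\omega\,dx=0$. Then $\cE_L(u_\delta)\le\lambda_2(\Omega_\delta)$, which is bounded above by \eqref{gap} and Step 2. Along a sequence that realizes $\liminf\lambda_2(\Omega_\delta)$, we may therefore assume that $u_\delta\to u$ in $L^2$ for some $u\in\mH(D)$. Since $u_\delta=0$ in $Z_\delta$,
\begin{align*}
\cE(u_\delta)\ge\frac{c_N}2\iint_{\rho\le|x-y|<1}\frac{|u_\delta(x)-u_\delta(y)|^2}{|x-y|^N}\,dx\,dy+\int_DW_{\delta,\rho}\,u_\delta^2\,dx.
\end{align*}
We let $\delta\to0$ and then $\rho\to0$. By \eqref{far} and Lemma~\ref{lem:pot},
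\begin{align*}
\liminf_{\delta\to0}\lambda_2(\Omega_\delta)\ge\cE_L(u)+\int Vu^2\,dx\ge C_0+\frac4N.
\end{align*}
Since $\eps$ is arbitrary, this proves the optimality for $k=1$.

\emph{Step 4: general $k$.} Take $k$ translates of $\Omega_\delta$ at mutual distance at least $\varrho>2$. The form $\cE_L$ on their union differs from the direct sum of the forms on the translates by at most $c_Nk|\Omega_\delta|\varrho^{-N}\|u\|_{L^2}^2$. As $\varrho\to\infty$, the $k$-th and $(k+1)$-th eigenvalues of the union therefore tend to $\lambda_1(\Omega_\delta)$ and $\lambda_2(\Omega_\delta)$.
\end{proof}

\section{The Payne--P\'olya--Weinberger conjecture}\label{sec:ppw}

\subsection{The test functions}

From now on $n=N\in\{2,3\}$, we write $x=r\theta$ with $\theta\in\mS^{N-1}$, and
\begin{align*}
\nu:=\frac N2-1,\qquad R:=j_{\nu,1},\qquad K:=K_N,\qquad m:=\frac{N+2}2,\qquad\kappa:=\frac2m.
\end{align*}
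Thus $\mu_1(B_R)=1$ and $\mu_2(B_R)=K$. The values of these constants are as follows.
\begin{center}
\begin{tabular}{c|cccc}
$N$&$R^2$&$KR^2=j_{\nu+1,1}^2$&$m$&$\kappa$\\
\hline
$2$&$5.7831\ldots$&$14.6819\ldots$&$2$&$1$\\
$3$&$9.8696\ldots$&$20.1907\ldots$&$5/2$&$4/5$
\end{tabular}
\end{center}

For real $\alpha\ge0$, let $\Lambda_\alpha:=\alpha(\alpha+N-2)$, $\varphi_\alpha(r):=r^{-\nu}J_{\nu+\alpha}(r)$, and $y_\alpha:=r\varphi_\alpha'/\varphi_\alpha$. Bessel's equation takes the form
\begin{align}\label{ric}
\cR y_\alpha=\Lambda_\alpha-r^2,\qquad\text{where }\ \cR y:=ry'+y^2+(N-2)y.
\end{align}
The functions $\varphi_1(\sqrt K\,r)$ and $\varphi_0(r)$ are positive in $(0,R)$ and have a simple zero at $R$. So their quotient is smooth in $[0,R]$ and positive in $(0,R]$. As in \cite{AB92}, we set
\begin{align*}
g(r):=c\,\frac{\varphi_1(\sqrt K\,r)}{\varphi_0(r)}\quad\text{for }r\le R,\qquad g(r):=1\quad\text{for }r\ge R,
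\end{align*}
where $c>0$ makes $g$ continuous. Then
\begin{align}\label{ode}
g''+\frac{N-1}rg'-\frac{N-1}{r^2}g+(K-1)g=-\frac{2y_0}r\,g'\qquad\text{in }(0,R).
\end{align}
Since $y_0$ has a pole at $R$, this forces $g'(R)=0$. In particular, $g\in C^1$. Let $b:=rg'/g$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:bessel}
In $(0,R)$ we have $0<b\le1$ and $b\,(y_m-y_0)\ge m$. In particular, $0\le g\le1$ and $y_m-y_0\ge m$.
\end{lemma}

Our test functions have the form $T\psi$, where $T$ is the bounded Lipschitz matrix field
\begin{align*}
T(x):=g(r)\gamma(\theta).
\end{align*}

\subsection{The angular term}

In this subsection, norms and scalar products are those of $L^2(\mS^{N-1})$. Let $\Sigma$ be the symmetric operator on $\cH_\ell$ that equals $\ell$ on $\cH_\ell^+$ and $-(\ell+N-2)$ on $\cH_\ell^-$. Then $\Sigma^2+(N-2)\Sigma=\Lambda_\ell$. Note that
\begin{align*}
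\Lambda_{\ell+1}-\Lambda_\ell=N-1+2\ell,\qquad\Lambda_{\ell-1}-\Lambda_\ell=N-1-2(\ell+N-2).
\end{align*}
So Lemma~\ref{lem:dec} gives, for every smooth $\Psi:\mS^{N-1}\to\R^d$,
\begin{align}\label{ang}
\|\nabla_\theta(\gamma\Psi)\|^2=\|\nabla_\theta\Psi\|^2+(N-1)\|\Psi\|^2+2\sum_{\ell\ge0}\langle\Sigma\Psi_\ell,\Psi_\ell\rangle.
\end{align}

\begin{lemma}\label{lem:ang}
Let $e\in\R^d$ be a unit vector, $\Psi\in\cH_\ell$, $W:=\Psi-(\Psi\cdot e)e$, and $\alpha:=\min\{\ell,m\}$. Then
\begin{align*}
2\langle\Sigma\Psi,\Psi\rangle\le2\alpha\|\Psi\|^2+\kappa(\Lambda_\ell-\Lambda_\alpha)\|W\|^2.
\end{align*}
\end{lemma}

\begin{proof}
For $\ell\le m$ this follows from $\Sigma\le\ell$. Let $\ell>m$ and let $\mathcal Y\subset\cH_\ell$ be the space of functions $Ye$ with $Y$ scalar. The vectors $\gamma_je$ are orthonormal, so
\begin{align*}
\|\nabla_\theta(\gamma Ye)\|^2=\sum_j\|\nabla_\theta(\theta_jY)\|^2=\|\nabla_\theta Y\|^2+(N-1)\|Y\|^2.
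\end{align*}
By \eqref{ang}, $\langle\Sigma v,v\rangle=0$ for all $v\in\mathcal Y$. Hence $\Sigma\mathcal Y\perp\mathcal Y$. The quadratic relation for $\Sigma$ now shows that $\Lambda_\ell^{-1/2}\Sigma$ is an isometry on $\mathcal Y$ and that $\mathcal Y\oplus\Sigma\mathcal Y$ is invariant under $\Sigma$.

Write $\Psi=v_1+\Lambda_\ell^{-1/2}\Sigma v_2+v_3$, with $v_1,v_2\in\mathcal Y$ and $v_3\perp\mathcal Y\oplus\Sigma\mathcal Y$. Then $\|W\|^2=\|v_2\|^2+\|v_3\|^2$ and
\begin{align*}
\langle\Sigma\Psi,\Psi\rangle&=2\Lambda_\ell^{1/2}\langle v_1,v_2\rangle-(N-2)\|v_2\|^2+\langle\Sigma v_3,v_3\rangle\\
&\le m\|v_1\|^2+\Big(\frac{\Lambda_\ell}m-N+2\Big)\|v_2\|^2+\ell\|v_3\|^2.
\end{align*}
The claim follows, because $\frac{\Lambda_\ell}m-N+2=m+\frac{\Lambda_\ell-\Lambda_m}m\ge\ell$ and $\kappa=2/m$.
\end{proof}

\subsection{An inequality on the whole space}

Let $I(f):=\int_{\R^N}\big(|\nabla f|^2-|f|^2\big)\,dx$.

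\begin{proposition}\label{prop:key}
There is $\eps>0$ with the following property. Let $e\in\R^d$ be a unit vector and let $\psi=ue+w\in H^1(\R^N;\R^d)$, where $u$ is scalar, $w\cdot e=0$, and $\int_{\mS^{N-1}}w(R\theta)\,d\theta=0$. Then
\begin{align}\label{key}
\int_{\R^N}\big(|\nabla(T\psi)|^2-K|T\psi|^2\big)\,dx+\eps\int_{|x|>R}|\psi|^2\,dx\le I(u)+(1+\kappa)I(w).
\end{align}
\end{proposition}

\begin{proof}
Both sides of \eqref{key} and the linear condition on $w$ are continuous in $H^1$. So we may assume that $u$ and $w$ are smooth with compact support. Let $\psi_\ell(r)=u_\ell(r)e+w_\ell(r)\in\cH_\ell$ be the component of degree $\ell$ of $\psi(r\,\cdot)$. Then $\psi_\ell(0)=0$ for $\ell\ge1$, and $w_0(R)=0$.

\emph{Step 1: reduction to one variable.} Since $g\in C^1$ and $g(0)=0$, an integration by parts gives
\begin{align*}
\int_{\R^N}|\partial_r(g\psi)|^2\,dx=\int_{\R^N}\Big(g^2|\partial_r\psi|^2-g\Big(g''+\frac{N-1}rg'\Big)|\psi|^2\Big)\,dx.
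\end{align*}
Combining this with \eqref{ang} and \eqref{ode}, we obtain
\begin{align}
I(\psi)-\int_{\R^N}\big(|\nabla(T\psi)|^2-K|T\psi|^2\big)\,dx
&=\int_{\R^N}\big((1-g^2)|\nabla\psi|^2+q|\psi|^2\big)\,dx\notag\\
&\quad-2\sum_{\ell\geq 0}\int_0^\infty g^2\langle\Sigma\psi_\ell,\psi_\ell\rangle\,r^{N-3}\,dr,\label{id}
\end{align}
where
\begin{align*}
q=-(1-g^2)-\frac{2g^2b\,y_0}{r^2}\quad\text{for }r<R,\qquad q=K-1-\frac{N-1}{r^2}\quad\text{for }r>R.
\end{align*}
For a function $f$ of $r$ with values in a Hilbert space, let
\begin{align*}
Q_\alpha(f)&:=\int_0^\infty\Big[(1-g^2)\Big(|f'|^2+\frac{\Lambda_\alpha}{r^2}|f|^2\Big)+\Big(q-\frac{2\alpha g^2}{r^2}\Big)|f|^2\Big]r^{N-1}\,dr,\\
I_\alpha(f)&:=\int_0^\infty\Big[|f'|^2+\Big(\frac{\Lambda_\alpha}{r^2}-1\Big)|f|^2\Big]r^{N-1}\,dr.
\end{align*}
The superscripts ``in'' and ``out'' denote the parts of these integrals over $(0,R)$ and $(R,\infty)$. We add $\kappa I(w)=\kappa\sum_\ell I_\ell(w_\ell)$ to \eqref{id}, and we use Lemma~\ref{lem:ang}, $g^2\le1$, and $\Lambda_\ell\ge\Lambda_\alpha$. This yields
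\begin{align}\label{red}
I(u)+(1+\kappa)I(w)-\int_{\R^N}\big(|\nabla(T\psi)|^2-K|T\psi|^2\big)\,dx\ge\sum_{\ell\ge0}\Big(Q_\alpha(u_\ell)+Q_\alpha(w_\ell)+\kappa I_\alpha(w_\ell)\Big),
\end{align}
where $\alpha=\min\{\ell,m\}\in\{0,1,2,m\}$ in each term.

We estimate these terms with a standard inequality. Let $A\ge0$ and $y$ be $C^1$ functions on an interval $(r_1,r_2)$. Expanding $A|f'-yf/r|^2\ge0$ and integrating by parts, we get
\begin{align}\label{hardy}
\int_{r_1}^{r_2}A|f'|^2r^{N-1}\,dr\ge\Big[Ay|f|^2r^{N-2}\Big]_{r_1}^{r_2}-\int_{r_1}^{r_2}\big(rA'y+A\,\cR y\big)|f|^2r^{N-3}\,dr.
\end{align}

\emph{Step 2: inside the ball.} Let $f$ be $u_\ell$ or $w_\ell$. Let $\tau:=\alpha/m\in[0,1]$ and $y:=\tau y_m+(1-\tau)y_0$. By \eqref{ric} and $y_m-y_0\ge m$,
\begin{align*}
\cR y=\tau\Lambda_m-r^2-\tau(1-\tau)(y_m-y_0)^2\le\Lambda_\alpha-r^2.
\end{align*}
We apply \eqref{hardy} in $(0,R)$ with this $y$ and with $A=1-g^2$, for which $rA'=-2g^2b$. The boundary term at $R$ vanishes, since $A$ has a double zero and $y$ has at most a simple pole. The one at $0$ vanishes, since $y(0)=0$ if $\ell=0$ and $f(0)=0$ if $\ell\ge1$. By the formula for $q$ and Lemma~\ref{lem:bessel},
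\begin{align}\label{Qin}
Q_\alpha^{\rm in}(f)\ge\int_0^R2g^2\big(b\,(y-y_0)-\alpha\big)|f|^2r^{N-3}\,dr=2\tau\int_0^Rg^2\big(b\,(y_m-y_0)-m\big)|f|^2r^{N-3}\,dr\ge0.
\end{align}
We also claim that
\begin{align}\label{Iin}
I_\alpha^{\rm in}(w_\ell)\ge-(N-1)R^{N-2}|w_\ell(R)|^2.
\end{align}
For $\ell=0$ this holds because $w_0(R)=0$ and $\mu_1(B_R)=1$. For $\ell\ge1$ we have $I_\alpha^{\rm in}\ge I_1^{\rm in}$, and we apply \eqref{hardy} with $A=1$ and $y=y_1$. Here $y_1(R)=-(N-1)$, since $\varphi_1=-\varphi_0'$ and $\varphi_0''(R)=-\frac{N-1}R\varphi_0'(R)$.

\emph{Step 3: outside the ball.} Here $g=1$. Since $N-1+2\alpha\le2N+1$, the table gives
\begin{align}\label{uout}
Q_\alpha^{\rm out}(u_\ell)\ge\Big(K-1-\frac{2N+1}{R^2}\Big)\int_R^\infty|u_\ell|^2r^{N-1}\,dr\ge\frac3{10}\int_R^\infty|u_\ell|^2r^{N-1}\,dr.
\end{align}
For $f=w_\ell$ we write
\begin{align*}
Q_\alpha^{\rm out}(f)+\kappa I_\alpha^{\rm out}(f)=\kappa\int_R^\infty\Big[|f'|^2+\Big(\frac S{R^2}-\frac{s_\alpha}{r^2}\Big)|f|^2\Big]r^{N-1}\,dr,
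\end{align*}
where
\begin{align*}
S:=\frac{(K-1-\kappa)R^2}\kappa,\qquad s_\alpha:=\frac{N-1+2\alpha}\kappa-\Lambda_\alpha.
\end{align*}
If $N=2$, then $S=3.11\ldots$ and $(s_0,s_1,s_2)=(1,2,1)$. If $N=3$, then $S=3.03\ldots$ and $(s_0,s_1,s_2,s_{5/2})=(\frac52,3,\frac32,0)$. In both cases $s_\alpha\le3<S$.

Let $\rho:=r/R\ge1$, $z:=\frac32\rho-\frac1{2\rho}\geq 1$, and $y:=-z-(N-2)$. Then $y(R)=-(N-1)$ and
\begin{align*}
\cR y=z^2+(N-2)z-rz'\le z^2+z-rz'=\frac94\rho^2-\frac32-\frac1\rho+\frac1{4\rho^2}\le3\rho^2-3.
\end{align*}
The last inequality holds because $\frac34\rho^2+\frac1\rho-\frac1{4\rho^2}$ equals $\frac32$ at $\rho=1$ and increases for $\rho\ge1$. So \eqref{hardy} with $A=1$ gives
\begin{align*}
\int_R^\infty\Big[|f'|^2+\Big(\frac3{R^2}-\frac3{r^2}\Big)|f|^2\Big]r^{N-1}\,dr\ge(N-1)R^{N-2}|f(R)|^2.
\end{align*}
Together with \eqref{Qin} and \eqref{Iin}, this shows that
\begin{align}\label{wall}
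Q_\alpha(w_\ell)+\kappa I_\alpha(w_\ell)\ge\frac{\kappa(S-3)}{R^2}\int_R^\infty|w_\ell|^2r^{N-1}\,dr.
\end{align}
Inserting \eqref{Qin}, \eqref{uout}, and \eqref{wall} into \eqref{red}, we obtain \eqref{key} with $\eps=\kappa(S-3)/R^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ppw}]
After a dilation we may assume that $\mu_k(\Omega)=1$. Let $X\subset H_0^1(\Omega)$ be the span of the first $k$ eigenfunctions. Then
\begin{align}\label{neg}
I(f)\le0\qquad\text{for all }f\in X.
\end{align}
For $|p|<1$, let $a_p:=-p/(1-|p|)$ and $t_p(x):=g(|x-a_p|)\frac{x-a_p}{|x-a_p|}$, with $t_p(a_p):=0$. Since $\Omega$ is bounded, $t_p\to p_0$ uniformly in $\Omega$ as $p\to p_0\in\mS^{N-1}$. Thus Lemma~\ref{lem:top} applies. After a translation of $\Omega$, it gives $\psi\in X^d\setminus\{0\}$ such that all components of $T\psi$ are orthogonal to $X$. These components belong to $H_0^1(\Omega)$, and $T\psi\ne0$ because $T(x)$ is invertible for $x\ne0$.

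Choose a unit vector $e$ such that $\int_{\mS^{N-1}}\psi(R\theta)\,d\theta$ is a multiple of $e$. Let $u:=\psi\cdot e$ and $w:=\psi-ue$. Since $e$ is constant, $u$ and all components of $w$ belong to $X$. By the variational characterization of $\mu_{k+1}$, Proposition~\ref{prop:key}, and \eqref{neg},
\begin{align}\label{final}
(\mu_{k+1}-K)\|T\psi\|_{L^2}^2+\eps\int_{|x|>R}|\psi|^2\,dx\le I(u)+(1+\kappa)I(w)\le0.
\end{align}
This proves \eqref{ppw}.

Suppose that $\mu_{k+1}=K$ and let $f\ne0$ be a component of $\psi$. By \eqref{final}, $f\in H_0^1(B_R)$. Since $I(f)\le0$ and $\mu_1(B_R)=1$, the function $f$ is a first eigenfunction of $B_R$. So it does not change sign and $I(f)=0$. As $f\in X$, it follows that $f$ is an eigenfunction of $\Omega$ with eigenvalue $\mu_k$. If $\Omega$ is connected, then only the simple eigenvalue $\mu_1$ has an eigenfunction of constant sign, and so $k=1$.

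Finally, a union of $k$ disjoint copies of a ball $B$ has $\mu_k=\mu_1(B)$ and $\mu_{k+1}=\mu_2(B)$.
\end{proof}

\begin{remark}\label{rem:dim}
The restriction $N\le3$ enters in Lemma~\ref{lem:bessel} and in Step 3. Lemma~\ref{lem:ang} needs $m\kappa\ge2$, whereas Lemma~\ref{lem:bessel} limits the size of $m$ and Step 3 needs $\kappa<K_N-1$. We have not been able to meet these requirements for $N\ge4$.
\end{remark}

\appendix

\section{An auxiliary lemma on Bessel functions}

We use the following classical facts, see \cite[Chapter XV]{W44}. The zeros $j_{\mu,n}$ increase with $\mu$, and $j_{\mu+1,n}<j_{\mu,n+1}$. The difference $j_{\mu,n+1}-j_{\mu,n}$ is less than $\pi$ for $\mu=0$ and greater than $\pi$ for $\mu>\frac12$. Furthermore, $\sum_nj_{\mu,n}^{-2}=\frac1{4(\mu+1)}$, and the product formula for $J_\mu$ gives
\begin{align}\label{ML}
y_\alpha(r)=\alpha-\sum_{n\ge1}\frac{2r^2}{j_{\nu+\alpha,n}^2-r^2}.
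\end{align}
Besides the table in Section~\ref{sec:ppw}, we need the values $j_{0,2}=5.5200\ldots$, $j_{2,1}=5.1356\ldots$, and $j_{3,1}=6.3801\ldots$ The use of the product formula to study $g$ goes back to Ashbaugh and Benguria.

\begin{proof}[Proof of Lemma~\ref{lem:bessel}]
Let $t:=r^2/R^2\in(0,1)$. We have $b(r)=y_1(\sqrt K\,r)-y_0(r)$, and the terms with $n=1$ in \eqref{ML} cancel. Hence
\begin{align*}
b=1-\sum_{i\ge1}b_it^i,\qquad b_i:=2\sum_{n\ge2}\bigg[\Big(\frac{j_{\nu+1,1}}{j_{\nu+1,n}}\Big)^{2i}-\Big(\frac{j_{\nu,1}}{j_{\nu,n}}\Big)^{2i}\bigg],
\end{align*}
and this power series has radius of convergence greater than $1$.

Each $b_i$ is positive, because $j_{\nu+1,n}/j_{\nu,n}<\sqrt K$ for $n\ge2$. Indeed, if $N=2$, then $j_{1,n}<j_{0,n}+\pi$, so the quotient is less than $1+\pi/j_{0,2}<1.57<\sqrt K$. If $N=3$, then $j_{1/2,n}=n\pi$, while $j_{3/2,n}$ is the $n$-th positive root of $\tan x=x$ and is less than $(n+\frac12)\pi$. So the quotient is less than $\frac54<\sqrt K$.

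Since $g'(R)=0$, we have $\sum_ib_i=1$. Therefore
\begin{align}\label{blow}
1\ge b\ge1-b_1t-(1-b_1)t^2=(1-t)\big(1+(1-b_1)t\big)>0.
\end{align}
Moreover, $b_1=\frac{KR^2}{N+2}-\frac{R^2}N$. By the table, $1-b_1>0.22$ if $N=2$ and $1-b_1>0.25$ if $N=3$.

\emph{The case $N=2$.} Let $a:=j_{2,1}^2/R^2>4.55$ and $\beta:=0.22$, so that $\beta a>1$. Since $j_{2,n}>j_{0,n}$, we may discard the terms with $n\ge2$ in the expansion of $y_2-y_0$. This gives
\begin{align*}
y_2-y_0\ge2+\frac{2t}{1-t}-\frac{2t}{a-t}=\frac2{1-t}\Big(1-\frac{t(1-t)}{a-t}\Big).
\end{align*}
By \eqref{blow},
\begin{align*}
b\,(y_2-y_0)\ge2(1+\beta t)\Big(1-\frac{t(1-t)}{a-t}\Big)=2+\frac{2t}{a-t}\big(\beta a-1+(1-2\beta)t+\beta t^2\big)\ge2.
\end{align*}

\emph{The case $N=3$.} Here $\nu+m=3$. Since $j_{3,1}>2\pi$, we have $j_{3,n}>(n+1)\pi=j_{1/2,n+1}$ for all $n$. We compare the $n$-th term of $y_m$ with the $(n+1)$-th term of $y_0$ in \eqref{ML} and obtain $y_m-y_0\ge\frac52+\frac{2t}{1-t}$. By \eqref{blow},
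\begin{equation*}
b\,(y_m-y_0)\ge\frac52\Big(1+\frac t4\Big)\Big(1-\frac t5\Big)=\frac52+\frac{t(1-t)}8\ge\frac52.\qedhere
\end{equation*}
\end{proof}

\end{document}
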